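# Cyclic hyperbolicity, products of trees, and virtual specialness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Genevois proved that a cocompact special group is cyclically hyperbolic if and only if it does not contain $F_2\times F_2$. We turn specialness from a hypothesis into a conclusion. In particular, if a CAT(0) cube complex has a factor system and contains no quasi-isometrically embedded $F_2\times F_2$, then every geometric action on it is virtually special. We also strengthen cyclic hyperbolicity itself: killing large powers of finitely many elements gives a cubulated hyperbolic group.

## 1. Introduction

A finitely generated group is *cyclically hyperbolic* if its Cayley graph becomes hyperbolic after coning off the cosets of finitely many cyclic subgroups. An action on a CAT(0) cube complex is *virtually special* if some finite-index subgroup acts freely with special quotient [HW].

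### Previous results

Genevois [G1, Theorem 1.1] showed that a virtually cocompact special group is cyclically hyperbolic if and only if it has no subgroup $F_2\times F_2$. He later showed that a cocompact special group contains $F_2\times F_2$ if and only if $F_2\times F_2$ quasi-isometrically embeds in it [G2, Theorem 1.4]. Both characterisations assume specialness. Hagen and Sisto [HSi] give obstructions to coarse embeddings of products of trees in hierarchically hyperbolic spaces.

Virtual specialness is automatic for cubulated hyperbolic groups [Ag], and for cubulated relatively hyperbolic groups under hypotheses on the peripheral subgroups [GM, OR]. Beyond relative hyperbolicity, the results I know concern particular classes. Examples are label-preserving lattices on universal covers of Salvetti complexes of graphs without induced squares [Hu], and certain graphs of cube complexes [HuW, Li]. Irreducible lattices in products of trees show that some hypothesis is needed [BM].

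### New results

Call an automorphism $g$ of a cube complex *tame* if the finite orbits of $\langle g\rangle$ on hyperplanes have bounded size. An action is *tame* if every element is. This holds, for instance, if hyperplane stabilisers are closed under taking roots. Factor systems were introduced in [BHS] and are recalled in §3.

**Theorem A.** *Let $G$ act geometrically on a CAT(0) cube complex $X$. The following are equivalent.*

1. *The action is virtually special and $G$ has no subgroup $F_2\times F_2$.*
2. *$G$ is cyclically hyperbolic and the action is tame.*
3. *$X$ has a factor system and there is no quasi-isometric embedding $F_2\times F_2\to X$.*

**Theorem B.** *Under these conditions there are infinite-order elements $z_1,\dots,z_k\in G$ (with $k\ge0$) such that, for all large even $N$, the group*
$$G/\langle\!\langle z_1^N,\dots,z_k^N\rangle\!\rangle$$
*is hyperbolic and acts geometrically on a CAT(0) cube complex. Any given finite subset of $G$ injects into this quotient when $N$ is large.*

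For special actions, (1)⇔(2) is Genevois's theorem. The main new content of Theorem A is that each of (2) and (3) forces virtual specialness. Condition (3) holds whenever $G$ is hyperbolic, so (3)⇒(1) extends Agol's theorem, which the proof uses. In (3), "quasi-isometric embedding" cannot be replaced by "subgroup", because there are commutative-transitive lattices in products of trees [Ra]. To my knowledge, Theorem B is new even for special groups.

**Corollary C.**

(a) *Under the conditions of Theorem A, every subgroup of $G$ is virtually abelian or virtually surjects onto $F_2$. In particular it is virtually abelian or SQ-universal, so [G1, Conjecture 1.7] holds for tame actions.*

(b) *Let $X$ be the universal cover of a compact special cube complex whose fundamental group does not contain $F_2\times F_2$. Then every geometric action on $X$ is virtually special.*

(c) *Let $\Gamma$ be a graph product of finite groups over a finite graph, with no subgroup $F_2\times F_2$. Then all uniform lattices in the cubical automorphism group of its right-angled building are commensurable up to conjugacy.*

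Part (c) is a partial answer to [Sh, Question 1.8].

### What is not proved

I do not know whether tameness can be dropped from (2), or the factor system from (3).

An obstruction to cyclic hyperbolicity with no tameness assumption is stated in [G1, Proposition 3.2], but its proof appears to have a gap. Claim 3.5 there produces a ray having bounded overlap with all translates of finitely many given axes. Consider a cocompact lattice on $T_1\times T_2$ in which the stabiliser of each vertex of $T_1$ is transitive on every sphere about that vertex [BM]. Then every segment of $T_1$ lies in a translate of any given axis in $T_1$, so no such ray exists. I do not use that proposition or its consequences.

### Method

We kill large powers of elements that direct the flats of $X$, and prove a small cancellation theorem for these relators, which may commute. We then cubulate the quotient and apply Agol's theorem.

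Deducing separability from Dehn filling goes back to [AGM]. Hyperbolic quotients by powers of commuting elements appear in [DHS, MS]. Ladder theorems, and the construction of walls by pairing antipodal hyperplanes, come from Wise's cubical small cancellation theory [Wi]. That theory does not apply directly, because our relators run along hyperplanes for unbounded distances.

## 2. Lines

### Conventions

Throughout, $G$ acts geometrically on $X$. We work with vertices and the graph metric $d$. Write $\mathcal W(x,y)$ for the set of hyperplanes separating $x$ and $y$, $I(x,y)$ for the interval, and $\mathcal N(J)$ for the carrier of a hyperplane $J$. A subgroup is *convex-cocompact* if it acts cocompactly on a nonempty convex subcomplex. We use the following standard facts.

* **Helly property.** Finitely many pairwise intersecting convex sets share a vertex.
* **Gates.** Let $Y$ be convex. The hyperplanes separating $x$ from its gate in $Y$ are those separating $x$ from $Y$. The hyperplanes separating the gates of $x$ and $y$ are those in $\mathcal W(x,y)$ that cross $Y$.
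* **Parallel sets.** Convex subcomplexes are *parallel* if the same hyperplanes cross them. The union of those parallel to $C$ is a convex product $P(C)=C\times C^\perp$. The hyperplanes of $C^\perp$ are exactly those transverse to all hyperplanes of $C$.
* **Cocompactness.** Suppose each vertex lies in finitely many members of a $G$-equivariant family $(Y_i)$ of nonempty subcomplexes. Then there are finitely many orbits of indices, and the stabiliser of $i$ acts cocompactly on $Y_i$.

A *rectangle* is a triple $(w;u,v)$ such that every hyperplane of $\mathcal W(w,u)$ is transverse to every hyperplane of $\mathcal W(w,v)$. It is a *square of size $R$* if $d(w,u)=d(w,v)=R$. In that case it spans an isometrically embedded $[0,R]^2$, crossed exactly by $\mathcal W(u,v)$. If $u,v\in I(x,y)$ and $w$ is the median of $x,u,v$, then $(w;u,v)$ is a rectangle.

### The line of a convex element

Call $a\in G$ *convex* if it has infinite order and $\langle a\rangle$ is convex-cocompact. Its *line* is the set of halfspaces
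$$\lambda(a)=\{D: a^nD\subsetneq D\text{ for some }n\ge1\}.$$
Put $-\lambda(a)=\lambda(a^{-1})$. We write $J\in\lambda$ if the hyperplane $J$ bounds a member of $\lambda$.

**Lemma 2.1.** *A positive power $z$ of $a$ acts cocompactly on a convex subcomplex $C$, called a* core, *that is crossed exactly by the hyperplanes of $\lambda(a)$. Each of these is dual to finitely many edges of $C$ and separates the two ends of $C$. Moreover $zD\subsetneq D$ for all $D\in\lambda(a)$.*

*Proof.* Let $\langle a\rangle$ act cocompactly on a convex $C_0$. After taking a power, $a$ fixes every halfspace of $C_0$ that has finite orbit. Let $C_1\subset C_0$ be the convex hull of an orbit. Hyperplanes crossing $C_1$ have infinite orbits, so each is dual to finitely many edges of $C_1$. Thus each either separates the two ends of $C_1$ or has a finite side in $C_1$. These finite sides have bounded size.

Let $C$ be $C_1$ with all finite sides removed. It is convex and $a$-invariant. It is nonempty by the Helly property, applied to a long interval of $C_1$ and the complements of the finitely many finite sides that meet it.

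Let $D$ be a halfspace whose hyperplane crosses $C$ and which contains the attracting end. For large $n$ we have $a^nD\cap C\subsetneq D\cap C$, hence $a^nD\subsetneq D$ by the Helly property. There are finitely many orbits of such $D$, so one $n$ works for all of them. Conversely, if $a^nD\subsetneq D$, then every $\langle a\rangle$-orbit meets both $D$ and its complement, so the hyperplane of $D$ crosses $C$. ∎

For a line $\lambda$ with core $C_\lambda$, put $P_\lambda=P(C_\lambda)$ and
$$d_\lambda(x,y)=\#\{J\in\mathcal W(x,y):J\in\lambda\},\qquad t_\lambda(x,y)=\sum_{D\in\lambda}\big(1_D(y)-1_D(x)\big).$$
The pseudometric $d_\lambda$ is additive along geodesics, and $\operatorname{diam}_\lambda$ denotes diameter for it. We have $t_\lambda(x,y)+t_\lambda(y,w)=t_\lambda(x,w)$.

Two terms of opposite sign in the sum come from transverse hyperplanes. Each hyperplane of $\lambda$ is transverse to boundedly many others in $\lambda$. Hence
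$$0\le d_\lambda-|t_\lambda|\le\text{const}.\tag{2.1}$$

Write $J\perp\lambda$ if $J$ is transverse to every hyperplane of $\lambda$. Call $\lambda$ and $\mu$ *orthogonal* if $J\perp\lambda$ for all $J\in\mu$. Call them *skew* if they are not orthogonal and $\mu\ne\pm\lambda$.

If a nontrivial power of $a$ preserves $J$, then $\mathcal N(J)$ contains an orbit of that power. Therefore
$$J\text{ has finite }\langle a\rangle\text{-orbit}\ \Longrightarrow\ J\perp\lambda(a).\tag{2.2}$$

**Lemma 2.2.** *Let $A\le G$ be virtually abelian. There are convex elements $a_1,\dots,a_p$, with $p\le\dim X$, forming a basis of a free abelian group that contains a finite-index subgroup of $A$. There is a convex product $Q=C_1\times\dots\times C_p$ of cores of the $a_i$ such that each $A$-orbit lies in a bounded neighbourhood of $Q$.*

*Proof.* Take a free abelian subgroup of maximal rank among those containing a finite-index subgroup of $A$. It is *highest*: no finite-index subgroup of it lies in an abelian subgroup of larger rank. By [WW, Theorem 3.6 and Lemma 4.2], a highest abelian subgroup acts geometrically on a convex product of quasilines, and has a finite-index subgroup with a basis $a_1,\dots,a_p$ such that $a_i$ acts only on the $i$th factor. Apply Lemma 2.1 in each factor and pass to powers. ∎

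If $x$ and $y$ are within $c$ of $Q$, then
$$\text{all but at most }2c\text{ hyperplanes of }\mathcal W(x,y)\text{ lie in }\lambda(a_1)\cup\dots\cup\lambda(a_p).\tag{2.3}$$

### Line systems

A *line system* $\Lambda$ is the set of $G$-translates of the lines $\pm\lambda(a)$, where $a$ ranges over a finite set of tame convex elements.

**Lemma 2.3.** *Given a line system, there are an integer $\tau\geq1$ and convex elements $z_\lambda$, for $\lambda\in\Lambda$, such that:*

* *$\lambda(z_\lambda)=\lambda$, $z_{-\lambda}=z_\lambda^{-1}$ and $z_{g\lambda}=gz_\lambda g^{-1}$;*
* *$z_\lambda D\subsetneq D$ for $D\in\lambda$, and $t_\lambda(x,z_\lambda x)=\tau$ for all $x$;*
* *$z_\lambda$ acts trivially on $C_\lambda^\perp$, so it fixes both sides of every $J\perp\lambda$;*
* *for $p\in P_\lambda$, the set $\mathcal W(p,z_\lambda^np)$ consists of $|n|\tau$ hyperplanes, all in $\lambda$.*

*Each vertex lies in $P_\lambda$ for only finitely many $\lambda\in\Lambda$.*

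*Proof.* Take $z$ and $C$ as in Lemma 2.1. Since $z$ fixes a vertex of the locally finite complex $C^\perp$, all its orbits there are finite. By tameness, after taking a power, $z$ acts trivially on $C^\perp$.

Let $E$ be the stabiliser of $\{\pm\lambda\}$. The kernel of its action on $C^\perp$ acts geometrically on $C$, so it contains $\langle z\rangle$ with finite index. A power of $z$ therefore generates a characteristic subgroup of this kernel, which is normal in $E$. So we can define $z_\lambda$ equivariantly.

The number $t_\lambda(x,z_\lambda x)$ is the number of $\langle z_\lambda\rangle$-orbits in $\lambda$. Taking further powers makes it independent of $\lambda$. The fourth item follows from the second and third. Finally, $z_\lambda$ determines $\lambda$ and moves each vertex of $P_\lambda$ by $\tau$, so the last assertion follows from properness. ∎

**Proposition 2.4.** *There is an integer $B\ge2$ such that the following hold for all $\lambda,\mu\in\Lambda$.*

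* **(L1)** *$d_\lambda\le|t_\lambda|+B$.*
* **(L2)** *A convex set $Y$ with $\operatorname{diam}_\lambda Y>B$ meets $P_\lambda$.*
* **(L3)** *If $\operatorname{diam}_\lambda\mathcal N(J)>B$, then $J\perp\lambda$.*
* **(L4)** *If $\mu\ne\pm\lambda$, they share at most $B$ hyperplanes. If they are skew, then $\operatorname{diam}_\lambda P_\mu\le B$.*
* **(L5)** *If they are skew and $d_\lambda(x,P_\mu)>B$, then $d_\mu(x,P_\lambda)=0$.*
* **(L6)** *If they are skew, $d_\lambda(w,P_\mu)\le B$ and $d_\mu(w,P_\lambda)\le B$, then $\min\{d_\lambda(w,y),d_\mu(w,y)\}\le3B$ for all $y$.*

*Moreover:*

* **(L7)** *If $H\le G$ acts cocompactly on a convex set $Y$, there is $n\ge1$ such that $z_\lambda^n\in H$ for every $\lambda\in\Lambda$ with $\operatorname{diam}_\lambda Y>n$.*

*Proof.* (L1) follows from (2.1).

We first prove (L7) for those $\lambda$ with $P_\lambda\cap Y\neq\emptyset$. They form finitely many $H$-orbits. So it suffices to show that a nontrivial power of $z_\lambda$ lies in $H$ when $\operatorname{diam}_\lambda Y=\infty$. The set $Y\cap P_\lambda$ is the gate image of $Y$, so it is a subproduct of $C_\lambda\times C_\lambda^\perp$ with infinite first factor. It therefore contains $z_\lambda^jp$ for some $p$ and infinitely many $j$. By cocompactness and properness, these elements $z_\lambda^j$ lie in finitely many cosets $Hg$. Two of them lie in the same coset, as required.

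Apply this to carriers and use (2.2). This gives (L3) whenever $\mathcal N(J)$ meets $P_\lambda$.

Now suppose a convex set $Y$ misses $P_\lambda$. The first edge of a shortest path from $P_\lambda$ to $Y$ is dual to a hyperplane $J$ separating them. Every hyperplane of $\lambda$ that crosses $Y$ is transverse to $J$, so $\operatorname{diam}_\lambda Y\le\operatorname{diam}_\lambda\mathcal N(J)$. This is at most $B$, because $J$ does not cross $P_\lambda$. This proves (L2), and hence (L3) and (L7) in general.

Apply (L7) to $\langle z_\mu\rangle$ acting on $C_\mu$. If $\lambda\ne\pm\mu$, the gate image of $C_\mu$ in $C_\lambda$ has uniformly bounded diameter. So the two lines share boundedly many hyperplanes.

Next apply (L7) to $\operatorname{Stab}(\mu)$ acting on $P_\mu$. If $\lambda\neq\pm\mu$ and $\operatorname{diam}_\lambda P_\mu$ is large, a power of $z_\lambda$ preserves $\mu$. Then every hyperplane of $\lambda$ crosses $P_\mu$. The common hyperplanes of $\lambda$ and $\mu$ form a finite set invariant under that power, so there are none. Thus the lines are orthogonal. After enlarging $B$, we have (L4).

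Property (L5) is a form of Behrstock's inequality. Let $x'$ be the gate of $x$ in $P_\mu$. By (L2), $I(x,x')$ contains some $p\in P_\lambda$, and $d_\mu(x,p)\le d_\mu(x,x')=0$.

For (L6), suppose $d_\lambda(w,y)>3B$. Then $d_\lambda(y,P_\mu)>B$ by (L4). So $d_\mu(y,P_\lambda)=0$, and $d_\mu(w,y)\le2B$. ∎

Let $\gamma$ be a geodesic from $x$ to $y$. The *$\lambda$-middle* of $\gamma$ is the possibly empty subpath of vertices $w$ with $d_\lambda(x,w)>3B$ and $d_\lambda(w,y)>3B$.

**Lemma 2.5.** *The $\lambda$-middle lies in $P_\lambda$. Middles of skew lines are disjoint.*

*Proof.* A halfspace containing a vertex of the middle also contains $x$ or $y$, so it meets $P_\lambda$ by (L2). This proves the first assertion. The second then follows from (L6). ∎

## 3. Ruling line systems

A line system is *ruling* if for every $L$ there is $R$ such that every square $(w;u,v)$ of size at least $R$ satisfies $d_\lambda(u,v)>L$ for some $\lambda\in\Lambda$.

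**Proposition 3.1.** *Under condition (2) of Theorem A there is a ruling line system.*

*Proof.* Let $\hat G$ be the hyperbolic cone-off. Apply Lemma 2.2 to each of the given cyclic subgroups, and let $\Lambda$ be the line system of the resulting elements.

Suppose $\Lambda$ is not ruling. Then for some $L$ there are arbitrarily large squares $(w;u,v)$ with $d_\lambda(u,v)\le L$ for all $\lambda\in\Lambda$. Fix a vertex $o$. Each such square defines a pseudometric on $G$:
$$\rho(g,h)=|\mathcal W(go,ho)\cap\mathcal W(u,v)|.$$
It is bounded on edges of the Cayley graph and, by (2.3), on each coned-off coset. The bounds do not depend on the square, so $\rho\le c\,d_{\hat G}$ for a uniform $c$.

The hyperplanes crossing the square are exactly those of $\mathcal W(u,v)$. Approximating its vertices by orbit points therefore gives a quasi-isometric embedding $[0,R]^2\to\hat G$ with constants independent of $R$. This contradicts hyperbolicity. ∎

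The next lemma is a variant of a splitting result of Nevo and Sageev [NS].

**Lemma 3.2.** *Let $H$ act geometrically on a product $E_1\times E_2$ of CAT(0) cube complexes, preserving the factors. Suppose the 3-regular tree does not quasi-isometrically embed in $E_1$. Then the stabiliser $A$ of a vertex $e\in E_2$ is virtually abelian. Also, any element of $H$ that fixes a vertex of one factor has a positive power acting trivially on that factor.*

*Proof.* The group $A$ acts geometrically on $E_1$, so it is virtually abelian or contains $F_2$ [SW]. A non-amenable graph of bounded degree contains a quasi-isometrically embedded 3-regular tree [BS]. So $A$ is virtually abelian.

By Lemma 2.2 for the action of $A$ on $E_1$, the complex $E_1$ lies in a bounded neighbourhood of a product of cores, with lines $\mu_1,\dots,\mu_p$. The hyperplanes of these lines are exactly the hyperplanes of $E_1$ having arbitrarily distant points on both sides. Their partition into lines is the equivalence relation generated by non-transversality. Hence a finite-index subgroup $H'\le H$ preserves each $\mu_i$.

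The formula $\phi(h)=(t_{\mu_i}(x,hx))_i$ defines a homomorphism $H'\to\mathbb Z^p$ that does not depend on $x\in E_1$. Let $M$ be its kernel. The image of $A\cap H'$ has finite index in $\mathbb Z^p$, so $M(A\cap H')$ has finite index in $H$. Since $A$ fixes $e$, the group $M$ acts cocompactly on $E_2$.

By (2.1) and (2.3), the $M$-orbits in $E_1$ have uniformly bounded size. So $M$ acts properly on $E_2$ and is finitely generated. It has only finitely many subgroups of each index, so a finite-index subgroup of $M$ acts trivially on $E_1$. Thus the kernel $H_2$ of the action of $H$ on $E_1$ acts geometrically on $E_2$.

For large $r$, the finite set $\{h\in H_2:d(e,he)\le r\}$ generates $H_2$, and the $H_2$-translates of the $r$-ball about $e$ cover $E_2$. The group $A$ permutes this set by conjugation and preserves this ball. Let $H_1\le A$ be the finite-index subgroup fixing both pointwise. It centralises $H_2$, and so acts trivially on $E_2$.

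The subgroup $H_1H_2$ is cocompact, so it has finite index in $H$. If $h_1h_2\in H_1H_2$ fixes a vertex of $E_i$, then $h_i$ has finite order. The last assertion follows. ∎

A *factor system* [BHS, Definition 8.1] is a family $\mathfrak F\ni X$ of nonempty convex subcomplexes with three properties.

* Each vertex lies in boundedly many members.
* It contains every nontrivial convex subcomplex parallel to a combinatorial hyperplane (a side of a carrier).
* For some $\xi\ge1$, the gate image of one member in another is a member whenever it has diameter at least $\xi$.

**Proposition 3.3.** *Under condition (3) of Theorem A there is a ruling line system, and $G$ is cyclically hyperbolic.*

*Proof.* We use orthogonal complements, as in [HSu]. For a nontrivial edge path $\pi$, let $F(\pi)$ be the convex subcomplex that contains the initial vertex of $\pi$ and is crossed exactly by the hyperplanes transverse to all hyperplanes crossed by $\pi$. For a single edge $e$, this is a combinatorial hyperplane. In general, $F(e\pi)$ is the gate image of $F(\pi)$ in $F(e)$.

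Let $\mathcal O$ be the set of all $F(\pi)$ of diameter at least $\xi$. By induction $\mathcal O\subset\mathfrak F$. The set $\mathcal O$ is $G$-invariant. It is also closed under parallelism: prepend to $\pi$ a shortest path from the parallel copy to the initial vertex of $\pi$.

Hence there are finitely many orbits of parallelism classes in $\mathcal O$, and the stabiliser of the class of $F$ acts geometrically on $P(F)=F\times F^\perp$. By (3), one of the two factors contains no quasi-isometrically embedded 3-regular tree. So Lemma 3.2 applies to this action.

*Every convex element is tame.* Let $z$ and $C$ be as in Lemma 2.1. By (2.2), it suffices to show that a power of $z$ acts trivially on $C^\perp$. This is clear if $C^\perp$ is finite.

Otherwise fix $w\in C$. The fibre $F=\{w\}\times C^\perp$ is a decreasing intersection of sets $F(\pi)\in\mathcal O$, where $\pi$ runs through longer and longer paths in $C$ starting at $w$. Only finitely many members of $\mathcal O$ contain $w$, so $F\in\mathcal O$. Now $z$ acts on $F\times F^\perp$ and fixes a vertex of the first factor. Apply Lemma 3.2.

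*The line system.* For one $F$ in each orbit of parallelism classes, choose a factor $E_1$ of $P(F)$ as in Lemma 3.2. By Lemma 2.2, $E_1$ lies in a bounded neighbourhood of a product of cores. Let $\Lambda$ be the line system given by all these cores.

Let $(w;u,v)$ be a rectangle with both sides of length at least $\xi$, and let $\pi$ be a geodesic from $w$ to $u$. Then $F=F(\pi)$ contains $w$ and $v$, so $F\in\mathcal O$. The pairs $\{w,v\}$ and $\{w,u\}$ lie in fibres of the two different factors of $P(F)$. So one of these pairs lies in a translate of a fibre of a chosen factor $E_1$. By (2.3), $\Lambda$ is ruling.

*Cyclic hyperbolicity.* This step follows the method of [G1, §2]. Form a graph $\hat X$ from $X^{(1)}$ by joining any two vertices that lie in a common fibre $C_\lambda\times\{*\}$ of some $P_\lambda$. There are finitely many orbits of such fibres. So $\hat X$ is quasi-isometric to the cone-off of $G$ over the cosets of finitely many subgroups $\langle z_\lambda\rangle$. By the previous paragraph, there is $c$ such that every rectangle satisfies
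$$\min\{\hat d(w,u),\hat d(w,v)\}\le c.$$

Fix $u\in I(x,y)$. Let $v$ run along a geodesic $\gamma$ from $x$ to $y$, and let $w$ be the median of $x,u,v$. Initially $w=v$, and finally $w=u$. Both distances above change by at most $2$ at each step, so at some moment both are at most $c+2$. Thus $I(x,y)$ lies in the $(2c+4)$-neighbourhood of $\gamma$ in $\hat X$.

Given a third vertex $y'$, take $\gamma$ through the median of $x,y,y'$. We see that $I(x,y)$ lies uniformly close to $I(x,y')\cup I(y',y)$ in $\hat X$. Also, $I(x,y)$ has diameter at most $1$ in $\hat X$ when $x$ and $y$ are adjacent there. By Bowditch's criterion [Bo, Proposition 3.1], a graph with a family of connected subgraphs having these two properties is hyperbolic. ∎

## 4. A ladder theorem

Fix a line system $\Lambda$. In §§4–5, "line" means a member of $\Lambda$. For an even integer $N$, put
$$\ell=N\tau,\qquad r_\lambda=z_\lambda^N,\qquad K=\langle r_\lambda:\lambda\in\Lambda\rangle\lhd G.$$
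The symbol $O(1)$ denotes a quantity bounded in terms of $B$ only, and we assume that $\ell$ is sufficiently large compared with $B$.

Define a $G$-invariant pseudometric
$$\|x,y\|=\max_{\lambda\in\Lambda}|t_\lambda(x,y)|\le d(x,y),$$
with value $0$ if $\Lambda$ is empty. By (L1), $\|x',y'\|\le\|x,y\|+B$ for all $x',y'\in I(x,y)$. Call the pair $(x,y)$ *short* if $\|x,y\|\le\ell/2+8B$.

**Lemma 4.1.** *If $t_\lambda(x,y)>\ell/2+8B$, then $d(x,r_\lambda^{-1}y)<d(x,y)$.*

*Proof.* Let $p,q\in P_\lambda$ be the endpoints of the $\lambda$-middle of a geodesic from $x$ to $y$. Then $t=t_\lambda(p,q)>\ell/2+B$, so
$$d_\lambda(p,r_\lambda^{-1}q)\le|t-\ell|+B<t\le d_\lambda(p,q).$$
Since $r_\lambda$ acts trivially on $C_\lambda^\perp$, we get $d(p,r_\lambda^{-1}q)<d(p,q)$. The triangle inequality finishes the proof. ∎

### Inserting relators

Suppose $\|x,y\|\le0.6\ell$, and let $\gamma$ be a geodesic from $x$ to $y$. Call $\lambda$ *long* if $t_\lambda(x,y)\ge0.1\ell$. There are finitely many long lines, by Lemmas 2.3 and 2.5.

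Choose a vertex in the middle of each long line. Number the long lines $\lambda_1,\dots,\lambda_m$ so that the chosen vertices $p_1,\dots,p_m$ occur in order along $\gamma$; they need not be distinct. Put $p_0=x$, $p_{m+1}=y$ and $s_i=t_{\lambda_i}(x,y)$.

For $S\subset\{1,\dots,m\}$, define $k_0=1$ and
$$k_i=\begin{cases}k_{i-1}r_{\lambda_i}^{-1}&\text{if }i\in S,\\ k_{i-1}&\text{if }i\notin S,\end{cases}\qquad k_S=k_m,\qquad\lambda_i^S=k_{i-1}\lambda_i=k_i\lambda_i.$$
For $i\in S$ we have $k_i=r_{\lambda_i^S}^{-1}k_{i-1}$. Let $\sigma_i$ be a geodesic from $k_{i-1}p_i$ to $k_ip_i$. It lies in $P_{\lambda_i^S}$ and crosses $\ell$ hyperplanes, all in $\lambda_i^S$.

The translated subpaths $k_i[p_i,p_{i+1}]$ of $\gamma$, together with the $\sigma_i$, form a path $\gamma_S$ from $x$ to $k_Sy$. Let $\gamma_S^{<i}$ and $\gamma_S^{>i}$ be its parts before and after $\sigma_i$, each including one endpoint of $\sigma_i$.

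The point of the next lemma is that its errors do not depend on $|S|$.

**Lemma 4.2.**

(a) *For $i\in S$, we have $d_{\lambda_i^S}(\gamma_S^{<i},\gamma_S^{>i})>3B$.*

(b) *For every $i$,*
$$t_{\lambda_i^S}(x,k_Sy)=s_i-\ell\,1_S(i)+O(1).$$
*Every line $\nu$ not of the form $\pm\lambda_i^S$ satisfies $|t_\nu(x,k_Sy)|\le0.1\ell+O(1)$.*

(c) *Each path $k_i[p_i,p_{i+1}]$ lies within $2\ell\dim X$ of $I(x,k_Sy)$.*

*Proof.* Given a line $\nu$, call $j\in S$ a *barrier* if $\lambda_j^S$ is skew to $\nu$. Count $0$ and $m+1$ as barriers too.

If $j\in S$ is not a barrier, then $r_{\lambda_j^S}$ preserves $\nu$. So for consecutive barriers $a<b$, the line $\nu_0=k_j^{-1}\nu$ is the same for all $a\le j<b$. For $a<j<b$, we have $\lambda_j^S=\pm\nu$ exactly when $\lambda_j=\pm\nu_0$, which happens for at most one $j$. For every other $j\in S$ in this range, $\sigma_j$ crosses no hyperplane of $\nu$. Call the part of $\gamma_S$ from $k_ap_a$ to $k_{b-1}p_b$ a *block*.

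(a) We prove by induction on $i\in S$ that
$$\operatorname{diam}_{\lambda_i^S}\gamma_S^{<i}\le d_{\lambda_i}(x,p_i)+B.\tag{4.1}$$
Let $\nu=\lambda_i^S$, and let $a$ be the last barrier before $i$. Then $\nu_0=\lambda_i$. The part of $\gamma_S$ from $k_ap_a$ to $k_{i-1}p_i$ has exactly $d_{\lambda_i}(p_a,p_i)$ edges dual to hyperplanes of $\nu$. If $a=0$, we are done.

Otherwise put $\mu=\lambda_a^S$, and note that $k_ap_i\in P_\nu$. For $w\in\gamma_S^{<a}$, the inductive hypothesis gives
$$d_\mu(w,k_ap_i)\ge\ell-\big(d_{\lambda_a}(x,p_a)+B\big)-d_{\lambda_a}(p_a,p_i)\ge0.4\ell-2B.$$
By (L4), $d_\mu(w,P_\nu)>B$. By (L5), $d_\nu(w,P_\mu)=0$. Since also $\sigma_a\subset P_\mu$, the set $\gamma_S^{<a}\cup\sigma_a$ has $\nu$-diameter at most $B$. This proves (4.1).

The same construction applied to the reverse of $\gamma$ gives the reverse of $k_S^{-1}\gamma_S$. Hence also $\operatorname{diam}_{\lambda_i^S}\gamma_S^{>i}\le d_{\lambda_i}(p_i,y)+B$. So the distance in (a) is at least $\ell-d_{\lambda_i}(x,y)-2B$, which exceeds $3B$.

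(b) Fix $\nu$. We first compute the change of $t_\nu$ along a block with barriers $a<b$.

Suppose $\nu_0=\pm\lambda_i$ for some $i$. By Lemma 2.5, neither $p_a$ nor $p_b$ lies in the $\lambda_i$-middle of $\gamma$. So this middle is contained in $[p_a,p_b]$ if $a<i<b$, and is disjoint from $[p_a,p_b]$ otherwise. Consequently:

* if $\nu=\pm\lambda_i^S$ with $a<i<b$, the change is $\pm(s_i-\ell\,1_S(i))+O(1)$;
* in every other case, the change has absolute value at most $0.1\ell+O(1)$.

Now let $j\in S$ be a barrier. By (a) and (L4), at least one of $\gamma_S^{<j}$ and $\gamma_S^{>j}$ is at $d_{\lambda_j^S}$-distance more than $B$ from $P_\nu$. By (L5) and (L4), the union of that part with $\sigma_j$ has $\nu$-diameter at most $B$. Call $j$ *left* if this holds for $\gamma_S^{<j}$, and *right* otherwise. Call $0$ left and $m+1$ right.

Consider the block between the last left barrier and the next barrier. The parts of $\gamma_S$ before and after it each have $\nu$-diameter at most $B$. So $t_\nu(x,k_Sy)$ differs by at most $2B$ from the change along this block, and the change along any other block is at most $B$ in absolute value.

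If $\nu=\lambda_i^S$, the block with $a<i<b$ has change of absolute value at least $0.1\ell-O(1)>B$. It is therefore the distinguished block. Both assertions follow.

(c) Let $w\in k_i[p_i,p_{i+1}]$. Its distance from $I(x,k_Sy)$ is the number of hyperplanes $J$ separating it from both $x$ and $k_Sy$. For each such $J$, choose dual edges $e$ and $e'$ of $\gamma_S$, before and after $w$ respectively. By (a) and (L3), $J\perp\lambda_j^S$ whenever $\sigma_j$ lies strictly between $e$ and $e'$.

Suppose neither edge lies in any $\sigma_j$. Then $e=k_ae_0$ and $e'=k_be_0'$ for distinct edges $e_0,e_0'$ of $\gamma$, and $k_bk_a^{-1}$ preserves $J$. So $e_0$ and $e_0'$ are dual to the same hyperplane, which is impossible on a geodesic.

Next take two such hyperplanes whose first edges lie in $\sigma_a$ and $\sigma_b$, with $a<b$. The first is transverse to every hyperplane of $\lambda_b^S$, and so to the second. Hence at most $\dim X$ of the $\sigma_j$ contain first edges. The same holds for second edges. Each $\sigma_j$ has $\ell$ edges, which gives the bound. ∎

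**Theorem 4.3.** *Suppose $k\in K$, $\|x,y\|\le0.55\ell$ and $\|x,ky\|\le0.55\ell$. Then, for any choice of $\gamma$ and the $p_i$, we have $k=k_S$ for some $S$.*

*Proof.* The argument is a version of van der Waerden's method for normal forms. Fix $x$, let $y$ vary, and write $|y|=\|x,y\|$. A *$c$-chain at $y$* is a sequence $g_0,\dots,g_n\in K$ such that $|g_jy|\le c\ell$ for all $j$ and each $g_{j+1}$ equals $r_\nu^{-1}g_j$ for some line $\nu$. Chains can be reversed.

**Step 1.** *Suppose $|y|\le0.6\ell$. Then:*

(i) *Every $0.7$-chain at $y$ starting at $1$ consists of elements $k_S$.*

(ii) *If such a chain ends at $g$ with $|gy|\le0.6\ell$, there is a $0.61$-chain from $1$ to $g$.*

(iii) *There is a $0.61$-chain from $1$ to some $g$ with $|gy|\le0.51\ell$.*

For (i), suppose $|r_\nu^{-1}k_Sy|\le0.7\ell$. Then $t_\nu(x,k_Sy)\ge0.3\ell$. By Lemma 4.2(b), either $\nu=\lambda_i^S$ with $i\notin S$, or $\nu=-\lambda_i^S$ with $i\in S$. In both cases $r_\nu^{-1}k_S=k_{S\triangle\{i\}}$.

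For (ii), write $g=k_S$. Lemma 4.2(b) gives $s_i\ge0.4\ell-O(1)$ for all $i\in S$. It then gives $|k_{S'}y|\le0.6\ell+O(1)$ for all $S'\subset S$. Add the elements of $S$ one at a time.

For (iii), do the same with $S=\{i:s_i>\ell/2\}$.

**Step 2.** For any vertex $y$, let $E_y$ be the set $\{g\in K:|gy|\le0.6\ell\}$ modulo $0.7$-chains at $y$. Apply Step 1 at the vertices $gy$. It shows that equivalent elements are joined by $0.61$-chains, and that each class has a representative with $|gy|\le0.51\ell$.

For adjacent vertices $y,y'$, define $E_y\to E_{y'}$ by $[g]\mapsto[g]$, using any representative with $|gy|\le0.59\ell$. This is well defined, because a $0.61$-chain at $y$ is a $0.7$-chain at $y'$. Using representatives with $|gy|\le0.51\ell$, we see that the composite around a backtrack or a 2-cube is the identity.

A *section* is a choice of $f(y)\in E_y$ for all $y$, compatible with these maps. Since $X$ is simply connected, each element of each $E_y$ extends to a unique section. Every section satisfies:

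(∗) If $f(y)=[g]$, and $|gw|\le0.59\ell$ for all $w$ on some path from $y$ to $y'$, then $f(y')=[g]$.

Let $f$ be the section with $f(x)=[1]$. The group $K$ acts on sections on the right, by $f^h(y)=[gh]$ where $f(hy)=[g]$.

**Step 3.** *The section $f$ is $K$-invariant.*

Let $r=r_\lambda$ and $p\in P_\lambda$. It suffices to show that $f^r(p)=f(p)$. Write $f(p)=[g]$ with $|gp|\le0.51\ell$. Put $\mu=g\lambda$, so that $gr^{-1}=r_\mu^{-1}g$.

Let $w$ run along a geodesic from $p$ to $rp$. Only hyperplanes of $\mu$ separate $gp$ from $gw$ or from $gr^{-1}w$. So for $\nu\ne\pm\mu$, (L4) gives $|t_\nu(x,\cdot)|\le0.51\ell+B$ at both of these points.

The number $t_\mu(x,gw)$ starts in $[-0.51\ell,0.51\ell]$ and increases by $1$ at each of the $\ell$ steps. Also $t_\mu(x,gr^{-1}w)=t_\mu(x,gw)-\ell$. Choose $w_0$ on the geodesic with $t_\mu(x,gw_0)\in[0.49\ell,0.51\ell]$. Then $|gw|\le0.52\ell$ up to $w_0$, and $|gr^{-1}w|\le0.52\ell$ from $w_0$ on.

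By (∗), $f(w_0)=[g]=[gr^{-1}]$, and then $f(rp)=[gr^{-1}]$. Hence $f^r(p)=[g]=f(p)$.

**Step 4.** Take $y$ and $k$ as in the statement. Applying (∗) along geodesics from $x$ gives $f(y)=[1]$ and $f(ky)=[1]$. So $[1]=f(y)=f^k(y)=[k]$ in $E_y$. Step 1(i) gives $k=k_S$. ∎

**Corollary 4.4.** *If $k\in K$, $\|x,y\|<0.1\ell$ and $\|x,ky\|\le0.55\ell$, then $k=1$. In particular, every nontrivial element of $K$ moves every vertex by more than $\ell/2$.*

*Proof.* There are no long lines, so $S=\emptyset$. For the second assertion take $y=x$. ∎

## 5. The quotient is hyperbolic and cubulated

Assume now that $\Lambda$ is ruling. Put $\bar G=G/K$ and $\bar X=K\backslash X^{(1)}$, and denote images by bars. The group $\bar G$ acts geometrically on $\bar X$. By Corollary 4.4, $X^{(1)}\to\bar X$ is a covering of graphs. By Lemma 4.1, a geodesic between vertices of $\bar X$ lifts to a geodesic whose endpoints form a short pair.

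**Lemma 5.1.** *There is $\kappa=\kappa(N)$ with the following property. Let $[x,y]$ and $[x',y']$ be geodesics in $X$ with $\|x,y\|\le0.54\ell$ and $\|x',y'\|\le0.54\ell$. If $d(\bar x,\bar x')\le1$ and $d(\bar y,\bar y')\le1$, then their images in $\bar X$ are at Hausdorff distance at most $\kappa$.*

*Proof.* After translating by $K$, we may assume that $d(x,x')\le1$ and $d(ky,y')\le1$ for some $k\in K$. By Theorem 4.3 and Lemma 4.2(c), the image of $[x,y]$ lies within $2\ell\dim X$ of the image of $I(x,ky)$. This interval lies within $2$ of $I(x',y')$.

Let $u\in I(x',y')$, and let $v\in[x',y']$ be at the same distance from $x'$. With the median of $x',u,v$ they form a square, and $d_\lambda(u,v)\le\ell$ for every $\lambda$. Since $\Lambda$ is ruling, $d(u,v)$ is bounded in terms of $\ell$. This gives one inclusion, and the other is symmetric. ∎

**Proposition 5.2.** *The group $\bar G$ is hyperbolic. If $H\le G$ is convex-cocompact, $n$ is as in (L7), and $N$ is a large even multiple of $n$, then $\bar H$ is quasiconvex.*

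*Proof.* By Lemma 5.1, geodesic bigons in $\bar X$ are uniformly thin. This includes bigons whose endpoints lie inside edges. A connected graph with this property is hyperbolic [Pa, Theorem 1.4]; see [Ka, Remark 2.3] for graphs that are not Cayley graphs.

Let $H$ act cocompactly on a convex set $Y$, and fix $o\in Y$. Represent an element of $\bar H$ by $h\in H$ with $d(o,ho)$ minimal. If $t_\lambda(o,ho)>\ell/2+8B$, then $r_\lambda\in H$ by (L7), and Lemma 4.1 contradicts minimality. So $(o,ho)$ is short. Geodesics from $o$ to $ho$ lie in $Y$. By Lemma 5.1, geodesics from $\bar o$ to $\bar h\bar o$ lie within $\kappa$ of $\bar Y$. ∎

### Walls

Put $h_\lambda=z_\lambda^{N/2}$. Let $\sim$ be the equivalence relation on hyperplanes generated by
$$J\sim kJ\quad(k\in K),\qquad J\sim h_\lambda J\quad(J\in\lambda\in\Lambda).$$
It is $G$-invariant.

Fix a vertex $o$. Given a class $\omega$, colour each vertex $w$ by the parity of $|\mathcal W(o,w)\cap\omega|$. Each $r_\lambda$ preserves $\omega$, so it either preserves all colours or swaps all colours. For $p\in P_\lambda$ we have
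$$\mathcal W(p,r_\lambda p)=\mathcal W(p,h_\lambda p)\sqcup h_\lambda\mathcal W(p,h_\lambda p),$$
and this set meets $\omega$ in an even number of hyperplanes. So $K$ preserves colours.

We obtain a partition of the vertices of $\bar X$ into two sides, the *wall* $\omega$. The edges joining its two sides are exactly the images of edges dual to members of $\omega$. Let $V_\omega$ be the set of their endpoints.

**Lemma 5.3.** *Let $J\sim J'$, $x\in\mathcal N(J)$ and $x'\in\mathcal N(J')$. There are $k\in K$, equivalent hyperplanes $J=J_0,\dots,J_n=kJ'$, lines $\mu_i$ containing $J_{i-1}$ and $J_i$, and a geodesic*
$$\alpha_0\beta_1\alpha_1\cdots\beta_n\alpha_n$$
*from $x$ to $kx'$, such that:*

* *$\alpha_i\subset\mathcal N(J_i)$;*
* *$\beta_i$ crosses only hyperplanes of $\mu_i$, and its length lies in $[\ell/2-2B,\ell/2]$;*
* *$\|x,kx'\|\le\ell/2+O(1)$.*

*Proof.* There are $k\in K$ and a sequence $J=J_0,\dots,J_n=kJ'$ with $J_{i-1}\in\mu_i$ and $J_i=h_{\mu_i}J_{i-1}$. Take $n$ minimal. Fix a side $D_0$ of $J$, and put $D_i=h_{\mu_i}D_{i-1}$.

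We can arrange that $D_{i-1}\in\mu_i$ for all $i$. Indeed, at the first failure, replace $\mu_i$ by $-\mu_i$, and translate the rest of the sequence and $k$ by $r_{\mu_i}^{-1}$. Among sequences of length $n$ with this property, choose one, together with $k$, minimising $d(x,kx')$. Put $y=kx'$.

We have $D_0\supsetneq\dots\supsetneq D_n$. Since $D_i\in\mu_i\cap\mu_{i+1}$, we have $\mu_{i+1}\ne-\mu_i$. Also $\mu_{i+1}\ne\mu_i$, since otherwise $J_{i+1}=r_{\mu_i}J_{i-1}$ and $n$ would not be minimal.

If $n=0$, let $\alpha_0$ be any geodesic from $x$ to $y$. Otherwise a geodesic from $x$ to $y$ passes in order through vertices $x_i\in\mathcal N(J_i)$, with $x_0=x$ and $x_n=y$. Reroute it between $x_{i-1}$ and $x_i$ through the gate $u_i$ of $x_i$ in $\mathcal N(J_{i-1})$, and then the gate $v_i$ of $u_i$ in $\mathcal N(J_i)$. It remains a geodesic. Let $\beta_i=[u_i,v_i]$. The remaining pieces $\alpha_i$ lie in the carriers by convexity.

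Every hyperplane crossing $\beta_i$ separates $\mathcal N(J_{i-1})$ from $\mathcal N(J_i)$. So it belongs to $\mathcal W(p,h_{\mu_i}p)$, where $p\in P_{\mu_i}\cap\mathcal N(J_{i-1})$. This set consists of $\ell/2$ hyperplanes of $\mu_i$. Both carriers have $\mu_i$-diameter at most $B$ by (L3), which gives the lower bound on the length of $\beta_i$.

It remains to bound $t_\nu(x,y)$ for a line $\nu$ with $t_\nu(x,y)>\ell/2+8B$. Suppose $J_i\perp\nu$ for some $i$. Then $r_\nu^{-1}$ fixes $D_i$, so we may translate the rest of the sequence and $k$ by $r_\nu^{-1}$. By Lemma 4.1 this decreases $d(x,y)$, a contradiction.

So each $\alpha_i$ has $\nu$-diameter at most $B$, and no $\mu_i$ is orthogonal to $\nu$. If $\mu_i\ne\pm\nu$, then by (L4) and Lemma 2.5, $\beta_i$ has $\nu$-diameter at most $B$ and is not contained in the $\nu$-middle. Consecutive lines $\mu_i$ are distinct up to sign. Hence the $\nu$-middle meets at most three of the $\beta_i$, and at most one of these has $\mu_i=\pm\nu$. Therefore $d_\nu(x,y)\le\ell/2+O(1)$. ∎

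**Lemma 5.4.** *In Lemma 5.3, suppose that $J\ne J'$ and $\|x,x'\|\le0.55\ell$. Then $J$ belongs to a line $\mu$ with $d_\mu(x,x')\ge\ell/2-O(1)$.*

*Proof.* Apply Theorem 4.3 to the geodesic from $x$ to $y=kx'$ given by Lemma 5.3. It gives $k^{-1}=k_S$.

If $n=0$, then $J\perp\lambda_i$ for every long line $\lambda_i$, by (L3). Hence $J'=k_SJ=J$, a contradiction.

So $n\ge1$, and one of $\pm\mu_1$ is a long line $\lambda_i$ with $s_i=\ell/2+O(1)$. We may choose $p_i$ on $\beta_1$. For $j<i$ we have $d_{\lambda_j}(x,p_i)>3B$, while $\operatorname{diam}_{\lambda_j}\beta_1\le B$. So $\operatorname{diam}_{\lambda_j}\alpha_0>B$, and $J\perp\lambda_j$.

It follows that $k_{i-1}J=J$, so $J\in\lambda_i^S$. By Lemma 4.2(b), $|t_{\lambda_i^S}(x,x')|=\ell/2+O(1)$, whether or not $i\in S$. ∎

**Proposition 5.5.** *The group $\bar G$ acts geometrically on the CAT(0) cube complex dual to the walls.*

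*Proof.* We use Sageev's construction; see [HrW]. Two vertices of $\bar X$ are separated by finitely many walls, and this number is their distance in the dual complex.

*Properness.* Let $\gamma=[x,y]$ be a lift of a geodesic of $\bar X$. Call a hyperplane crossing $\gamma$ *single* if no other hyperplane crossing $\gamma$ is equivalent to it. Distinct single hyperplanes give distinct walls separating $\bar x$ from $\bar y$.

By Lemma 5.4, every other hyperplane crossing $\gamma$ belongs to a line $\lambda$ with $d_\lambda(x,y)\ge0.49\ell$. For each such pair $\pm\lambda$, choose an edge of $\gamma$ dual to some $J_\lambda\in\lambda$, having an endpoint $w$ with
$$d_\lambda(x,w),\ d_\lambda(w,y)\in[0.2\ell,0.3\ell].$$

Suppose $J_\lambda$ also belongs to a line $\mu\ne\pm\lambda$. Then $\lambda$ and $\mu$ are skew. The carrier $\mathcal N(J_\lambda)$ meets both $P_\lambda$ and $P_\mu$, and has diameter at most $B$ for both $d_\lambda$ and $d_\mu$. So (L6) gives $d_\mu(x,w)\le3B$ and $d_\mu(w,y)\le3B$.

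Thus distinct pairs $\pm\lambda$ give distinct hyperplanes $J_\lambda$. Also, no line containing $J_\lambda$ has more than $0.3\ell$ hyperplanes crossing $\gamma$ on either side of $w$. By Lemma 5.4, $J_\lambda$ is single.

Each line has at most $0.6\ell$ hyperplanes crossing $\gamma$. So at least $d(\bar x,\bar y)/\ell$ walls separate $\bar x$ from $\bar y$, and the action is metrically proper.

*Cocompactness.* This is Sageev's standard argument. By Lemmas 5.3 and 5.1, all the sets $V_\omega$ are $q$-quasiconvex for one constant $q$. Their $q$-neighbourhoods are therefore connected.

Suppose $d(V_\omega,V_{\omega'})>q$. Then $V_\omega$ lies in one side $U'$ of $\omega'$, and $V_{\omega'}$ lies in one side $U$ of $\omega$. No edge leaves the complement of $U\cup U'$, so this complement is empty. Hence the two walls do not cross.

So pairwise crossing walls have pairwise $q$-close sets $V_\omega$. In a hyperbolic graph, any finite family of pairwise $q$-close, $q$-quasiconvex sets meets a common ball whose radius does not depend on the family [CDV]. Each such ball meets boundedly many $V_\omega$. Thus families of pairwise crossing walls have bounded size and fall into finitely many orbits. A maximal cube is determined by its family of walls, so the action is cocompact. ∎

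## 6. Separability and the main theorems

A subset of a group is *separable* if it is closed in the profinite topology.

**Theorem 6.1.** *Suppose there is a ruling line system. Then every product $H_1\cdots H_n$ of convex-cocompact subgroups of $G$ is separable, and the action is virtually special.*

*Proof.* Let $g\notin H_1\cdots H_n$, and fix a vertex $o$. Let $N$ be a large even multiple of the integers given by (L7) for the $H_i$. In particular, we require $d(o,go)<0.1\ell$.

Suppose $Kg$ meets $H_1\cdots H_n$. Choose $u=h_1\cdots h_n$ in the intersection with $d(o,uo)$ minimal. We claim that $(o,uo)$ is short.

Otherwise $t_\lambda(o,uo)>\ell/2+8B$ for some $\lambda$. Then $d_\lambda(bo,bh_io)>\ell/(2n)$ for some $i$, where $b=h_1\cdots h_{i-1}$. Since $\ell$ is large, (L7) gives $b^{-1}r_\lambda b\in H_i$. So $r_\lambda^{-1}u$ also lies in $Kg\cap H_1\cdots H_n$, and Lemma 4.1 contradicts minimality.

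Corollary 4.4 now gives $u=g$, which is false. Therefore $\bar g\notin\bar H_1\cdots\bar H_n$.

By Propositions 5.2 and 5.5, $\bar G$ is a cubulated hyperbolic group and the $\bar H_i$ are quasiconvex. Quasiconvex subgroups of such a group are separable [Ag, HW]. In a hyperbolic group whose quasiconvex subgroups are separable, finite products of quasiconvex subgroups are separable [Mi, Theorem 1.1]. So a finite quotient separates $g$ from $H_1\cdots H_n$.

Virtual specialness follows by the argument of Haglund and Wise [HW], which we recall. The trivial subgroup is separable, and $G$ has finitely many conjugacy classes of finite subgroups. So $G$ is virtually torsion-free.

Let $H_J$ be the subgroup preserving each side of $J$. It acts cocompactly on $\mathcal N(J)$. There are finitely many orbits of pairs $(J,J')$ of equal or transverse hyperplanes. For each pair, the set of $g$ with $\mathcal N(J)\cap g\mathcal N(J')\ne\emptyset$ is a finite union of double cosets $H_JgH_{J'}$.

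By separability, there is a torsion-free normal subgroup $G_0$ of finite index such that, for every pair, each such $g\in G_0$ lies in $H_JH_{J'}$. The case $J=J'$ excludes one-sided, self-intersecting and self-osculating hyperplanes in $G_0\backslash X$. The transverse case excludes inter-osculation. ∎

**Lemma 6.2.** *If there is a ruling line system $\Lambda$, then $G$ has no subgroup $F_2\times F_2$.*

*Proof.* For a set $\Delta\subset\Lambda$ of pairwise orthogonal lines, the group $Z_\Delta=\langle z_\lambda:\lambda\in\Delta\rangle$ is finitely generated and abelian. The sets $P_\lambda$, for $\lambda\in\Delta$, share a vertex by (L2) and the Helly property. So the groups $Z_\Delta$ fall into finitely many conjugacy classes.

We claim that every subgroup $A\cong\mathbb Z^2$ meets some $Z_\Delta$ nontrivially. Take $a_i$ and $C_i$ as in Lemma 2.2, and apply (L7) to each core.

* If $\lambda(a_i)\in\Lambda$, then $a_i$ and $z_{\lambda(a_i)}$ have a common nontrivial power.
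* If $\lambda(a_i)\notin\Lambda$, then $\operatorname{diam}_\lambda C_i$ is bounded uniformly over $\lambda\in\Lambda$.

Each product $C_i\times C_j$ contains arbitrarily large squares, so the second case occurs for at most one $i$. Thus some $Z_\Delta$ contains a subgroup of corank at most one in $\langle a_1,\dots,a_p\rangle$. The claim follows.

By Theorem 6.1 and [HW], a finite-index subgroup $G_0$ embeds in a right-angled Artin group. So $G_0$ is residually torsion-free nilpotent [DK]. The groups $Z_\Delta\cap G_0$ fall into finitely many $G_0$-conjugacy classes.

There is therefore a homomorphism $\phi$ from $G_0$ to a torsion-free nilpotent group that is injective on all of them. Indeed, if one of the kernels is nontrivial, adding a suitable further torsion-free nilpotent factor to the target lowers its rank.

By the claim, $\ker\phi$ contains no $\mathbb Z^2$. But if $G$ contained $F_2\times F_2$, then $\ker\phi$ would meet both factors nontrivially. ∎

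**Proof of Theorem A.** Each of (2) and (3) gives a ruling line system, by Propositions 3.1 and 3.3. Theorem 6.1 and Lemma 6.2 then give (1).

Assume (1), and let $G_0$ be a finite-index subgroup acting freely with special quotient. The universal cover of a compact special cube complex has a factor system [BHS, Proposition B]. By [G2, Theorem 1.4], as stated in the introduction, $F_2\times F_2$ does not quasi-isometrically embed in $G_0$. So (3) holds, and $G$ is cyclically hyperbolic by Proposition 3.3.

It remains to check tameness. The complex $X$ embeds convexly and $G_0$-equivariantly in the universal cover of the Salvetti complex of a right-angled Artin group [HW]. There, hyperplane stabilisers are retracts. Since right-angled Artin groups have unique roots, retracts are closed under taking roots. So an element of $G_0$ fixes every hyperplane on which it has a finite orbit. Hence the action of $G$ is tame, and (2) holds. ∎

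**Proof of Theorem B.** Take a ruling line system, and let $z_1,\dots,z_k$ represent the conjugacy classes of the $z_\lambda$. Then $K=\langle\!\langle z_1^N,\dots,z_k^N\rangle\!\rangle$. Apply Propositions 5.2 and 5.5 and Corollary 4.4. ∎

**Proof of Corollary C.** (a) A finite-index subgroup of $G$ embeds in a finitely generated right-angled Artin group. Every subgroup of such a group is abelian or surjects onto $F_2$ [AM].

(b) Condition (3) holds by Theorem A, and it depends only on $X$.

(c) The group $\Gamma$ acts geometrically and virtually specially on its building [Sh, Proposition 5.11]. So the building satisfies (3). By Proposition 3.3 and Theorem 6.1, the convex-cocompact subgroups of every uniform lattice are separable. The main theorem of [Sh] says that a uniform lattice with this property is commensurable to $\Gamma$ up to conjugacy. ∎
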